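\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathscr{G}}
\newcommand{\calC}{\mathscr{C}}
\newcommand{\calK}{\mathscr{K}}
\newcommand{\calT}{\mathscr{T}}
\newcommand{\Bl}{\mathscr{B}}
\newcommand{\JG}{\mathrm{J}_\Gamma}
\newcommand{\Gc}{\Gamma^{\mathrm c}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sfd}{\mathsf{d}}

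\title[Griffith's criterion for free cracks]{Griffith's criterion along the front of a free crack \\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the scalar Francfort--Marigo model for quasistatic crack growth in any dimension $d\geq2$, and show that its solutions comply with Griffith's criterion, with no assumption on the shape, the topology, or the time regularity of the crack. We examine a point at the instant when the crack reaches it by continuous growth. At almost every such point, and at most scales, the crack is asymptotically a half-hyperplane with the point on its edge, and the displacement is asymptotically the square-root singular field with exactly the critical stress intensity factor. The result applies to all the evolutions of Francfort and Larsen, and also when the stability condition carries a quadratic viscous correction, as for visco-energetic solutions.
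\end{abstract}

\maketitle

\section{Introduction}

In the theory of brittle fracture proposed by \textsc{Francfort} and \textsc{Marigo} \cite{FM} (see also \cite{BFM}), neither the path of a crack nor the timing of its growth is prescribed. Both are determined by two energies. In the scalar model, which describes antiplane shear when $d=2$, the body is an open set $\Omega\subset\R^d$, the displacement is a function $u\colon\Omega\to\R$ which may jump across the crack $\Gamma$, and the two energies are
\begin{itemize}
\item[-] the \emph{stored energy} $\frac12\int_\Omega|\nabla u|^2\dd x$;
\item[-] the \emph{dissipated energy} $\calH^{d-1}(\Gamma)$.
\end{itemize}
We take the elastic modulus and the toughness equal to $1$. A quasistatic evolution $t\mapsto(u(t),\Gamma(t))$, driven by a boundary displacement, is required to satisfy:
\begin{enumerate}
\item[(I)] \emph{irreversibility}: the crack increases with time;
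\item[(S)] \emph{stability}: no enlargement of the crack releases more energy than it costs;
\item[(E)] \emph{energy balance}: the total energy changes by the work of the loading.
\end{enumerate}
Existence was proved in \cite{DMT} for planar cracks with a bounded number of components, and in \cite{FL,DMFT} for arbitrary rectifiable cracks in every dimension. For the visco-energetic solutions of \cite{MS,DRST}, a higher order correction is added to (S), and an extra cost is paid at jumps.

The theory was designed as an extension of that of \textsc{Griffith} \cite{Gri}, but the two look very different. Griffith's criterion is a local law. It presupposes that the crack has a front, near which the displacement has a square-root singularity, and it states that the front advances only where the strength of this singularity is critical. Conditions (I), (S), (E) are global. They mention no front, and the crack that they produce is merely a rectifiable set. It is therefore a basic question whether the variational evolutions obey the law that they are meant to extend.

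The known answers assume that the crack is regular. In dimension two, Griffith's criterion is derived in \cite[Sec.\ 8]{DMT} for quasistatic evolutions, and in \cite[Sec.\ 6]{DRST} for visco-energetic solutions, under the hypothesis that finitely many tips move along disjoint smooth arcs. Stress intensity factors and energy release rates have been defined for less regular planar cracks in \cite{LT,CFM,CL,BCL}, and a measure-valued energy release rate in dimension three was studied in \cite{Bul}. The recent solution of the Mumford--Shah conjecture \cite{Dea} concerns planar minimizers without the irreversibility constraint. In dimension $d\geq3$ we know of no result which shows that a free variational crack has a front at all, or that this front satisfies Griffith's criterion. The closest analogue is perhaps \cite{FKP}, where a pointwise law for the contact line of a droplet is recovered from an energy balance. There the moving set lies in a fixed plane, whereas here the surface that carries the front is also unknown.

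\subsection*{Griffith's criterion without regularity assumptions}
Let $\tau(x)$ be the time at which the point $x$ breaks, and let $\Gc$ be the part of the crack that is created by continuous growth, i.e., not at a jump time. Let
\begin{equation}\label{Ustar}
U_*(y):=2\sqrt{\varrho/\pi}\,\sin(\vartheta/2),\qquad (y_1,y_d)=(\varrho\cos\vartheta,\varrho\sin\vartheta),\quad|\vartheta|<\pi .
\end{equation}
This function jumps across the half-hyperplane $A_*:=\{y_d=0,\ y_1\leq0\}$. The energy release rate of $\kappa U_*$ is $\kappa^2$, so Griffith's criterion for a moving front reads $\kappa^2=1$.

Our main result, \textbf{Theorem \ref{thm:main}} below, concerns the rescaled states
\[
r^{-1/2}\,u(\tau(x))(x+r\,\cdot),\qquad r^{-1}\big(\Gamma(\tau(x))-x\big),\qquad x\in\Gc .
\]
It says that, up to rotations and additive constants, they converge to $U_*$ and $A_*$ as $r\to0$, in the mean with respect to the point $x$ and to the logarithm of the scale $r$. The existence of a front, its flatness, the square-root singularity, and the critical value of the stress intensity factor are thus all consequences of (I), (S), and (E).

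There are three main steps in the proof.
\begin{enumerate}
\item \emph{Recent crack cannot be healed with profit.} Conditions (S) and (E) show that the state at time $t$ almost minimizes the total energy among all cracks containing $\Gamma(s)$, $s<t$. The error is of order $h^{3/2}$, where $h$ measures the crack growth and the loading in $[s,t]$. Since the exponent exceeds $1$, these errors can be summed over nested time grids.
\item \emph{The old crack is negligible at most scales.} When $d\geq3$ infinitely many points move at the same time, possibly at incomparable speeds, and the front could be preceded by a cloud of small cracks. We use grids with steps $h_{i+1}\approx h_i^{5/4}$, so that only $O(\log N)$ of them matter for the first $N$ dyadic scales. Tolsa's square function theorem \cite{Tol} provides enough flatness to keep the cloud from growing in so few stages. A porosity estimate and a chaining argument of Rademacher--Menshov type then lead from the grid times to the exact time $\tau(x)$. It follows that typical blow-ups are Mumford--Shah minimizers with a planar crack, hence minimizers of the thin one-phase problem of \cite{CRS}.
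\item \emph{Irreversibility forces flatness.} By the Weiss formula of \cite{AP,DS}, typical blow-ups are cones. By (I), the cones at neighboring points are nested, and this leaves only the half-hyperplane. The use of ordered cones is borrowed from the theory of generic regularity, cf.\ \cite{FY}.
\end{enumerate}
Our compactness and decay arguments follow the pattern of \cite{DCL}. We do not prove convergence at \emph{every} small scale, and we do not treat vectorial elasticity; see Remark \ref{rmk:scope}.

\paragraph{\bf Plan of the paper.}
Section \ref{s:2} collects the tools that we quote. In Section \ref{s:3} we define the class of evolutions and state the main results. Section \ref{s:4} contains the basic estimates, the time grids, and the choice of typical points. Blow-ups of almost minimal states are studied in Section \ref{s:5}. In Section \ref{s:6} we show that typical blow-ups at the breaking time are minimizers. They are classified in Section \ref{s:7}, where the proofs are concluded.

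\section{Notation and preliminaries}\label{s:2}

We fix $d\geq2$ and set $n:=d-1$, $q:=2d/n>2$, and $r_j:=2^{-j}$. We write $\calH$ for the $n$-dimensional Hausdorff measure, $\omega_n$ for the volume of the unit ball of $\R^n$, and $B_r:=B_r(0)$. For an open set $D$, the space $SBV^2(D)$ consists of the $v\in SBV(D)$ with $\nabla v\in L^2$ and $\calH(J_v)<\infty$, see \cite{AFP}. We set
\[
\calE(v;D):=\tfrac12\int_D|\nabla v|^2\dd x,\qquad T_\lambda v:=\max\{-\lambda,\min\{v,\lambda\}\}.
\]
Inclusions involving jump sets are meant up to $\calH$-null sets. The constants $c,C$ may depend on $d$ and on the evolution under consideration.

Besides Ambrosio's compactness and semicontinuity theorem \cite[Thms.\ 4.7, 4.8]{AFP}, we use the following three results. The first is the Poincar\'e inequality of \cite{DCL} (cf.\ \cite[Thm.\ 4.14]{AFP}), transferred from a ball by a bi-Lipschitz map.

\begin{theorem}\label{thm:poincare}
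Let $D\subset B_1$ be open and convex and contain a ball of radius $1/4$. Let $v\in SBV^2(D)$ and let $m$ be a median of $v$ in $D$. Then there is a set $\omega\subset D$ with
\[
|\omega|\leq C\,\calH(J_v)^{d/n},\qquad\|v-m\|_{L^q(D\setminus\omega)}\leq C\|\nabla v\|_{L^2(D)} .
\]
\end{theorem}

We call $U\in SBV^2_{\rm loc}(\R^d)$ a \emph{global minimizer} if it minimizes $\calE(\cdot\,;B)+\calH(J_{(\cdot)}\cap B)$, in every ball $B$, with respect to compactly supported perturbations.

\begin{theorem}[\cite{DCL}]\label{thm:density}
There is $c_*=c_*(d)>0$ such that, if $U$ is a global minimizer and $A$ is the support of $\calH\res J_U$, then $\calH(A\setminus J_U)=0$ and $\calH(J_U\cap B_\rho(y))\geq c_*\rho^n$ for all $y\in A$ and $\rho>0$.
\end{theorem}

\begin{theorem}[{\cite[Thm.\ 1.1]{Tol}}]\label{thm:tolsa}
Let $\Gamma\subset\R^d$ be countably $n$-rectifiable with $\calH(\Gamma)<\infty$, and set
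\[
\beta_\Gamma(x,r):=\inf_P\,r^{-n-2}\int_{\Gamma\cap B_r(x)}\dist(y,P)^2\dd\calH(y),
\]
the infimum being over all affine hyperplanes. Then $\sum_{j\geq0}\beta_\Gamma(x,r_j)<\infty$ for $\calH$-a.e.\ $x\in\Gamma$.
\end{theorem}

Most of our competitors come from the following construction.

\begin{lemma}\label{l:glue}
Let $u,V\in SBV^2(B_L)$ with $V\in L^2$, let $m\in\R$, $\lambda>0$, and $z:=T_\lambda(u-m)$. For a.e.\ $\rho\in(0,L)$ and every $\delta\in(0,\rho)$ there is $v\in SBV^2(B_L)$, equal to $u$ outside $B_\rho$, such that, with $R:=B_\rho\setminus B_{\rho-\delta}$,
\begin{gather*}
J_v\cap\overline B_\rho\subset(J_V\cap B_\rho)\cup(J_u\cap R)\cup\big(\partial B_\rho\cap\{|u-m|>\lambda\}\big),\\
\calE(v;B_\rho)\leq\calE(V;B_\rho)+C\int_R\big(|\nabla u|^2+|\nabla V|^2+\delta^{-2}|z-V|^2\big)\dd y .
\end{gather*}
\end{lemma}

\begin{proof}
In $B_\rho$ take $v:=m+\varphi V+(1-\varphi)z$, where $\varphi$ is a cut-off function between $B_{\rho-\delta}$ and $B_\rho$. For a.e.\ $\rho$ both traces of $u$ on $\partial B_\rho$ agree with $u$, and the assertions follow.
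\end{proof}

\section{Stable evolutions: definition and main results}\label{s:3}

Let $\Omega\subset\R^d$ be a bounded open set with Lipschitz boundary, let $\partial_D\Omega\subset\partial\Omega$ be relatively open, and let $g\in AC([0,T];H^1(\Omega))$. For $v\in SBV^2(\Omega)$ we write $\calE(v):=\calE(v;\Omega)$ and
\[
J^t_v:=J_v\cup\{x\in\partial_D\Omega:\ v(x)\neq g(t)(x)\}.
\]

\begin{definition}\label{def:evol}
Let $\mu\geq0$. A map $[0,T]\ni t\mapsto(u(t),\Gamma(t))$ is a \emph{stable evolution} if the following conditions hold.
\begin{enumerate}
\item[(I)] The sets $\Gamma(t)\subset\Omega\cup\partial_D\Omega$ are Borel, countably $n$-rectifiable, and increasing in $t$, with $\calH(\Gamma(T))<\infty$. Moreover, $u(t)\in SBV^2(\Omega)$ and $J^t_{u(t)}\subset\Gamma(t)$. We denote by $\JG$ the countable set of discontinuity points of $t\mapsto\calH(\Gamma(t))$.
\item[(S)] For every $t\notin\JG$ and $v\in SBV^2(\Omega)$,
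\[
\calE(u(t))\leq\calE(v)+a+\mu a^2,\qquad\text{where }a:=\calH(J^t_v\setminus\Gamma(t)).
\]
\item[(E)] For all $s<t$,
\[
\calE(u(t))+\calH(\Gamma(t)\setminus\Gamma(s))\leq\calE(u(s))+\int_s^t\!\!\int_\Omega\nabla u(r)\cdot\nabla\dot g(r)\dd x\dd r .
\]
\end{enumerate}
\end{definition}

For bounded $g$, the quasistatic evolutions of \cite{FL} are stable evolutions with $\mu=0$. For $\mu>0$, (S) is the stability condition of \cite{MS} with a quadratic viscous correction. We require only an inequality in (E), so any additional dissipation at jumps is allowed.

The \emph{breaking time} of $x\in\Gamma(T)$ and the \emph{continuously grown crack} are
\[
\tau(x):=\inf\{t:\ x\in\Gamma(t)\},\qquad\Gc:=\{x\in\Gamma(T)\cap\Omega:\ \tau(x)>0,\ \tau(x)\notin\JG\}.
\]
Up to a null set, $\Gc$ is what remains of $\Gamma(T)\cap\Omega$ after removing the initial crack and the increments at jump times. Observe that
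\begin{equation}\label{noatoms}
\calH(\Gc\cap\{\tau=t\})=0\qquad\text{for every }t .
\end{equation}

\paragraph{\bf Blow-ups.}
We consider pairs $(\xi,\zeta)$, where $\xi\in L^2_{\rm loc}(\R^d;\R^d)$ and $\zeta$ is a nonnegative Radon measure. Strong $L^2_{\rm loc}$ convergence of $\xi$, together with local weak$^*$ convergence of $\zeta$, is induced by the distance
\begin{equation}\label{metric}
\sfd\big((\xi,\zeta),(\xi',\zeta')\big):=\sum_{l\geq1}2^{-l}\min\Big\{1,\ \|\xi-\xi'\|_{L^2(B_l)}+\Big|\int\varphi_l\dd(\zeta-\zeta')\Big|\Big\},
\end{equation}
for a suitable sequence $\varphi_l\in C_c(B_l)$ with $|\varphi_l|\leq1$. Extending $\nabla u(t)$ by zero, we set
\[
\Bl(t,x,r):=\Big(r^{1/2}\nabla u(t)(x+r\,\cdot),\ \calH\res\tfrac{\Gamma(t)-x}{r}\Big).
\]
With $U_*$ and $A_*$ as in \eqref{Ustar}, the set of \emph{critical flat fronts} is
\[
\calK:=\big\{\big(\nabla(U_*\circ O),\ \calH\res O^{-1}A_*\big):\ O\in O(d)\big\}.
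\]

\begin{theorem}[Griffith's criterion]\label{thm:main}
Every stable evolution, in every dimension $d\geq2$, satisfies
\begin{equation}\label{main}
\lim_{r\to0}\frac1{|\log r|}\int_r^1\int_{\Gc}\sfd\big(\Bl(\tau(x),x,\rho),\calK\big)\dd\calH(x)\,\frac{\dd\rho}\rho=0 .
\end{equation}
\end{theorem}

A direct computation gives $\int_{B_\rho}|\nabla(\kappa U_*)|^2=\kappa^2\omega_n\rho^n$. Hence the first quantity in \eqref{rates} below is the energy release rate measured at scale $\rho$.

\begin{corollary}\label{cor:main}
For $\calH$-a.e.\ $x\in\Gc$ there is a set of radii $\mathcal R_x\subset(0,1)$ with
\[
\limsup_{r\to0}\frac1{|\log r|}\int_{\mathcal R_x\cap(r,1)}\frac{\dd\rho}\rho=1,
\]
such that $\sfd(\Bl(\tau(x),x,\rho),\calK)\to0$ as $\rho\to0$ in $\mathcal R_x$. In particular, along $\mathcal R_x$,
\begin{equation}\label{rates}
\frac1{\omega_n\rho^n}\int_{B_\rho(x)}|\nabla u(\tau(x))|^2\dd y\to1,\qquad\frac{\calH(\Gamma(\tau(x))\cap B_\rho(x))}{\omega_n\rho^n}\to\frac12 .
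\end{equation}
\end{corollary}

\begin{remark}\label{rmk:scope}
When the front is smooth and moves with normal velocity $V$, the measure $\calH\res\Gc$ is $V\dd\calH^{d-2}\dd t$. Thus Theorem \ref{thm:main} corresponds to the classical identity $(1-\kappa^2)V=0$, while the inequalities $V\geq0$ and $\kappa^2\leq1$ correspond to (I) and (S). Three limitations should be noted. The theorem allows an exceptional set of scales, and we do not know whether it can be removed. The proof uses truncations and the Weiss formula, and so it is confined to the scalar model. Finally, our competitors may be disconnected, so the nucleation costs of \cite{DRST} are not covered.
\end{remark}

\section{Setup for the blow-up analysis}\label{s:4}

From now on a stable evolution is fixed.

\subsection{Estimates at a fixed time}
We say that a pair $(u,\Gamma)$, with $J_u\subset\Gamma$, is \emph{stable in the ball} $B$ if
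\[
\calE(u;B)\leq\calE(v;B)+2\calH\big((J_v\setminus\Gamma)\cap B\big)\qquad\text{whenever }\{v\neq u\}\Subset B .
\]
Choose $\bar r>0$ with $\mu\calH(\partial B_{\bar r})\leq1$, and let $t\notin\JG$, $r\leq\bar r$, and $B=B_r(x)\Subset\Omega$. Testing (S) with the function that vanishes on a slightly smaller ball and equals $u(t)$ elsewhere, we get
\begin{equation}\label{upper}
\calE(u(t);B)\leq2\calH(\partial B)= Cr^n .
\end{equation}
Then $(u(t),\Gamma(t))$ is stable in $B$: use (S) if $\mu a\leq1$, and \eqref{upper} otherwise. Stability is invariant under the rescaling $r^{-1/2}u(x+r\,\cdot)$, $(\Gamma-x)/r$.

For $\Gamma'\subset\Gamma$, the gain obtainable in $B$ when only $\Gamma'$ is irreversible is
\[
D(u,\Gamma',\Gamma;B):=\sup_{\{v\neq u\}\Subset B}\Big\{\calE(u;B)+\calH\big((\Gamma\setminus\Gamma')\cap B\big)-\calE(v;B)-\calH\big((J_v\setminus\Gamma')\cap B\big)\Big\}.
\]
It is nonnegative and increases with $B$, and
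\begin{equation}\label{forget}
D(u,\emptyset,\Gamma;B)\leq D(u,\Gamma',\Gamma;B)+\calH(\Gamma'\cap B).
\end{equation}
We abbreviate $D(s,t;B):=D(u(t),\Gamma(s),\Gamma(t);B)$.

For $0<b\leq1/8$, we call $\Gamma$ \emph{$b$-flat} if some hyperplane $P$ meeting $B_{1/4}$ satisfies
\[
\calH\big(\{y\in\Gamma\cap B_1:\ \dist(y,P)>b\}\big)\leq b .
\]
The point of the next lemma is that the errors depend on $b$, and not on the area of the crack.

\begin{lemma}\label{l:local}
There is $c_1>0$ with the following property. Let $(u,\Gamma)$ be stable in $B_1$, with $\Gamma$ $b$-flat and $\calH(\Gamma\cap B_1)\leq c_1$. Let $m$ be a median of $u$ in $B_1$ and $e(\rho):=\rho^{-n}\int_{B_\rho}|\nabla u|^2$. Then
\begin{enumerate}
\item[(i)] $|B_1\cap\{|u-m|>\lambda\}|\leq C\big((\sqrt{e(1)}/\lambda)^q+b\big)$ for all $\lambda>0$;
\item[(ii)] $e(1/4)\leq\max\{\frac12e(1),C\sqrt b\}$;
\item[(iii)] $\calH((\Gamma\setminus\Gamma')\cap B_{1/2})\leq D(u,\Gamma',\Gamma;B_1)+C(\sqrt{e(1)}+b)$ for every Borel set $\Gamma'\subset\Gamma$.
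\end{enumerate}
\end{lemma}

\begin{proof}
As in \eqref{upper}, stability gives $e(1)\leq C$.

$\vartriangleright$ (i): Apply Theorem \ref{thm:poincare} in $B_1$ and in the two components of $B_1\cap\{\dist(\cdot,P)>b\}$. If $c_1$ is small, the exceptional sets fill a small fraction of each component. Hence the three medians differ by at most $C\sqrt{e(1)}$. The slab and the exceptional sets of the two components have volume at most $Cb$. On the rest of $B_1$ we use Chebyshev's inequality.

$\vartriangleright$ (ii): Suppose that no choice of $c_1$ and $C$ works. Then there are pairs with $\calH(\Gamma_k\cap B_1)\to0$ and $e_k(1/4)>\max\{\frac12e_k(1),k\sqrt{b_k}\}$. In particular, $b_k\to0$ and $\sqrt{b_k}=o(e_k(1))$. Set
\[
\hat u_k:=(u_k-m_k)/\sqrt{e_k(1)},\qquad\lambda_k:=b_k^{-1/4},\qquad z_k:=T_{\lambda_k}\hat u_k .
\]
By (i), $|\{|\hat u_k|>s\}|\leq C(s^{-q}+b_k)$ for all $s>0$. Since $q>2$ and $b_k\lambda_k^2\to0$, the functions $z_k^2$ are equi-integrable. By Ambrosio's theorem, along a subsequence $z_k\to U$ in $L^2(B_1)$, with $U\in H^1(B_1)$. We may also assume that $|\nabla\hat u_k|^2\dd y$ converges weakly$^*$ to a measure $\alpha\geq|\nabla U|^2\dd y$. Moreover $|\{|\hat u_k|>\lambda_k\}|\leq C\sqrt{b_k}$, so that along a further subsequence
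\[
\calH\big(\partial B_\rho\cap\{|\hat u_k|>\lambda_k\}\big)=o(e_k(1))\qquad\text{for a.e.\ }\rho .
\]
Fix such a $\rho$ with $\alpha(\partial B_\rho)=0$, and let $V\in H^1(B_1)$ satisfy $\{V\neq U\}\Subset B_\rho$. Glue $V$ to $\hat u_k$ by Lemma \ref{l:glue}, and use the result, scaled back, in the stability inequality. The only new crack lies on $\partial B_\rho$, and its cost vanishes after division by $e_k(1)$. Letting $k\to\infty$ and then $\delta\to0$, we find $\alpha(B_\rho)\leq\int_{B_\rho}|\nabla V|^2$. Hence $\alpha=|\nabla U|^2\dd y$ in $B_1$ and $U$ is harmonic. As $|\nabla U|^2$ is subharmonic with integral at most $1$,
\[
\frac12\leq\lim_{k\to\infty}\frac{e_k(1/4)}{e_k(1)}=4^n\int_{B_{1/4}}|\nabla U|^2\dd y\leq\frac14,
\]
a contradiction.

$\vartriangleright$ (iii): Apply Lemma \ref{l:glue} with $V=0$, $\delta=1/4$, and any $\lambda>e(1)^{1/4}$. By (i) we can choose $\rho\in(3/4,1)$ so that $N:=\partial B_\rho\cap\{|u-m|>\lambda\}$ satisfies $\calH(N)\leq C(\sqrt{e(1)}+b)$. The resulting $v$ has $J_v\subset(\Gamma\setminus B_{1/2})\cup N$ and $\calE(v;B_1)\leq C(e(1)+\lambda^2)$. Insert $v$ in the definition of $D$ and let $\lambda\downarrow e(1)^{1/4}$.
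\end{proof}

\subsection{Comparison of two times}
We measure time by the nondecreasing function
\[
\sigma(t):=\calH(\Gamma(t))+\int_0^t\|\nabla\dot g(r)\|\dd r ,
\]
where $\|\cdot\|$ is the norm of $L^2(\Omega)$.

\begin{lemma}\label{l:two}
There is $c_2>0$ with the following property. Let $s\leq t$ lie outside $\JG$, with $\sigma(t)-\sigma(s)\leq h\leq1$. Then
\begin{enumerate}
\item[(i)] $\|\nabla u(t)-\nabla u(s)\|^2\leq Ch$;
\item[(ii)] if $0<\eps\leq1$ and finitely many disjoint balls $B^\alpha\Subset\Omega$, with radii $\rho_\alpha\leq\bar r$, satisfy
\[
D(s,t;B^\alpha)>\eps\rho_\alpha^n\qquad\text{and}\qquad\Lambda:=\sum_\alpha\rho_\alpha^n\leq c_2\eps^2,
\]
then $\Lambda\leq Ch^{3/2}/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma:=g(t)-g(s)$, so that $\|\nabla\gamma\|\leq h$. Testing (S) with $g$ shows that $\calE(u(\cdot))$ is bounded outside $\JG$.

$\vartriangleright$ (i): Condition (S) at time $s$, tested with $u(t)-\gamma$, gives $\calE(u(s))\leq\calE(u(t))+Ch$. By (S) at time $t$, $u(t)$ minimizes $\calE$ in the affine space $\{v:J^t_v\subset\Gamma(t)\}$. This space contains $u(s)+\gamma$. Therefore
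\[
\tfrac12\|\nabla(u(s)+\gamma-u(t))\|^2=\calE(u(s)+\gamma)-\calE(u(t))\leq Ch .
\]

$\vartriangleright$ (ii): By (i), the work in (E) equals $\int_\Omega\nabla u(t)\cdot\nabla\gamma$ up to $Ch^{3/2}$. Given $v$, add (E) to condition (S) at time $s$ tested with $v-\gamma$. With $a:=\calH(J^t_v\setminus\Gamma(s))$ we obtain
\begin{equation}\label{almostmin}
\calE(u(t))+\calH(\Gamma(t)\setminus\Gamma(s))-\calE(v)-a\leq\mu a^2+h\|\nabla v-\nabla u(t)\|+Ch^{3/2}.
\end{equation}
Let $v$ agree with $u(t)$ outside the balls and, in each $B^\alpha$, with a competitor whose gain exceeds $\eps\rho_\alpha^n$. Then the left-hand side of \eqref{almostmin} is at least $\eps\Lambda$. Since each gain is positive, \eqref{upper} yields
\[
a+\|\nabla v-\nabla u(t)\|^2\leq C(h+\Lambda).
\]
Hence $\eps\Lambda\leq C(h^{3/2}+\Lambda^{3/2})$. For small $c_2$ the last term is absorbed in the left-hand side.
\end{proof}

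By (i), the map $(x,r)\mapsto\Bl(\tau(x),x,r)$ is Borel on $\Gc\times(0,1)$.

\subsection{Time grids and typical points}
Let $\mathcal I$ be a dyadic interval of length $2^{-k}$ such that $\Delta_{\mathcal I}:=\{x\in\Gc:\sigma(\tau(x))\in\mathcal I\}$ has positive measure. By \eqref{noatoms} we can choose $t_{\mathcal I}\in\tau(\Delta_{\mathcal I})$ with $\calH(\Delta_{\mathcal I}\cap\{\tau\leq t_{\mathcal I}\})\leq4^{-k}$. Let $\calT_k$ be the set of the times chosen for the intervals of length $1,2^{-1},\dots,2^{-k}$. Then $\calT_k\subset\calT_{k+1}$, $\calT_k\cap\JG=\emptyset$, and $\#\calT_k\leq C2^k$. We define
\[
t^k(x):=\max\{t\in\calT_k:\ t<\tau(x)\},\qquad k_i:=\lfloor(5/4)^i\rfloor,\qquad t_i(x):=t^{k_i}(x).
\]
For $k'\leq k$, $t^{k'}(x)$ is the largest point of $\calT_{k'}$ not exceeding $t^k(x)$. In particular, it is determined by $t^k(x)$. We also write $\beta:=\beta_{\Gamma(T)}$ and
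\[
\Theta(x,i,r):=r^{-n}\,\calH\big(\Gamma(t_i(x))\cap B_r(x)\big).
\]

\begin{lemma}\label{l:typical}
There are compact sets $\Sigma\subset\Gc$, with $\calH(\Gc\setminus\Sigma)$ as small as we wish, for which the following properties hold with suitable constants $K$ and $i_0$.
\begin{enumerate}
\item[(P1)] As $r\to0$, $\calH\res\frac{\Gamma(T)-x}r$ converges to $\calH\res\Pi_x$, for a hyperplane $\Pi_x\ni0$, uniformly for $x\in\Sigma$.
\item[(P2)] $\sum_j\beta(x,r_j)\leq K$ for $x\in\Sigma$.
\item[(P3)] $\sigma(\tau(x))-\sigma(t^k(x))\leq2^{-k}$ for $x\in\Sigma$ and $k\geq k_{i_0}$.
\item[(P4)] $D(t_{i-1}(x),t_i(x);B_r(x))\leq2^{-i}r^n$ for $x\in\Sigma$, $i>i_0$, and $r^n\leq8^{-i}$.
\item[(P5)] For each $i\geq i_0$, $\Theta(x,i,r)\to0$ as $r\to0$, uniformly for $x\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Egorov's theorem it is enough to check each property at a.e.\ $x\in\Gc$, with constants depending on $x$. Property (P1) is the existence of tangent planes, and (P2) is Theorem \ref{thm:tolsa}. Property (P3) follows from the choice of $t_{\mathcal I}$ and the Borel--Cantelli lemma. Property (P5) holds because $x\notin\Gamma(t_i(x))$, and each of the countably many sets $\Gamma(t)$, $t\in\bigcup_k\calT_k$, has density zero at a.e.\ point outside it.

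To prove (P4), fix a large $i$ and set $\eps:=2^{-i}$, $h:=2^{-k_{i-1}}$. Let $t\in\calT_{k_i}$, let $s$ be the largest point of $\calT_{k_{i-1}}$ not exceeding $t$, and suppose that $\sigma(t)-\sigma(s)\leq h$. Call a ball $B\Subset\Omega$ of radius $r$ bad if $r^n\leq8^{-i}$ and $D(s,t;B)>\eps r^n$. For large $i$, both $8^{-i}$ and the bound $Ch^{3/2}/\eps$ of Lemma \ref{l:two}(ii) are below $c_2\eps^2/2$. Adding one ball at a time, we see that every disjoint family of bad balls satisfies $\sum r^n\leq Ch^{3/2}/\eps$. By Vitali's lemma, the union of all the bad balls is covered by balls satisfying the same bound, with a larger $C$. Summing over $t\in\calT_{k_i}$, we obtain a total of at most
\[
C\,2^i\,2^{k_i-\frac32k_{i-1}}\leq C\,2^i\,2^{-k_{i-1}/4},
\]
which is summable in $i$. Hence the points covered for infinitely many $i$ form an $\calH$-null set. Together with (P3), this proves (P4).
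\end{proof}

We fix such a set $\Sigma$, and let the constants depend on it. By (P1), for small $r$,
\begin{equation}\label{ahlfors}
\tfrac12\omega_nr^n\leq\calH(\Gamma(T)\cap B_r(x))\leq2\omega_nr^n\qquad\text{for all }x\in\Sigma .
\end{equation}

\section{Blow-ups of almost minimal states}\label{s:5}

Let $x\in\Sigma$ and $i\geq i_0$, and let $\eta>0$ be smaller than $1$, $\bar r$, and $\dist(\Sigma,\partial\Omega)$. We say that $(x,i,r)$ is \emph{$\eta$-minimal} if
\[
r\leq\eta^2\qquad\text{and}\qquad D\big(u(t_i(x)),\emptyset,\Gamma(t_i(x));B_{r/\eta}(x)\big)\leq\eta\,r^n .
\]

\begin{proposition}\label{p:compact}
Let $(x_k,i_k,\rho_k)$ be $\eta_k$-minimal, with $\eta_k\to0$. Then, along a subsequence, $\Pi_{x_k}\to\Pi$ and
\[
\Bl(t_{i_k}(x_k),x_k,\rho_k)\to(\nabla U,\calH\res J_U).
\]
Here $U$ is a global minimizer with $J_U\subset\Pi$. It is $\frac12$-H\"older continuous on each side of $\Pi$, with a uniform constant, and $|U(y)|\leq C|y|^{1/2}$.
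\end{proposition}

\begin{proof}
\textbf{Step 1: the two sides are tied at $x$.} Let $x\in\Sigma$, $i\geq i_0$, and let $\nu_x$ be a unit normal to $\Pi_x$. Let $m^\pm(r)$ be medians of $u(t_i(x))$ in the caps
\[
\{y\in B_r(x):\ \pm(y-x)\cdot\nu_x>r/4\}.
\]
By (P1) these caps contain a crack of area $o(r^n)$, uniformly in $x$ and $i$. The caps of radii $r$ and $r/2$ overlap in a fixed fraction of their volume. Hence Theorem \ref{thm:poincare} and \eqref{upper} give $|m^\pm(r)-m^\pm(r/2)|\leq Cr^{1/2}$ for $r$ below a uniform threshold. By (P5) and Theorem \ref{thm:poincare} in the whole ball, $m^+(r)-m^-(r)\to0$ as $r\to0$. Summing over the scales we conclude that, below the uniform threshold,
\begin{equation}\label{tied}
|m^+(r)-m^-(r)|\leq Cr^{1/2}.
\end{equation}

\textbf{Step 2: compactness.} Let $(u_k,\Gamma_k)$ be the rescaled pairs, with the median $m^+(\rho_k)$ subtracted before rescaling. We may assume $\Pi_{x_k}\to\Pi$. By \eqref{upper} and (P1), the energies and the areas are locally bounded, and $\calH\res\Gamma_k\to0$ locally outside $\Pi$. Apply Ambrosio's theorem to the truncations of $u_k$, and Theorem \ref{thm:poincare} and \eqref{tied} to caps on either side of $\Pi$. We obtain a subsequence converging a.e.\ to a finite function $U$, which is locally of class $H^1$ in each closed half-space. By \eqref{upper}, $\int_{B_\rho(y)}|\nabla U|^2\leq C\rho^n$ for all balls, so Morrey's lemma gives the H\"older continuity. Passing to the limit in \eqref{tied}, we see that the two traces of $U$ agree at $0$. After subtracting a constant, $|U(y)|\leq C|y|^{1/2}$.

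For $V\in SBV^2_{\rm loc}$ put $\alpha_V:=\frac12|\nabla V|^2\dd y+\calH\res J_V$. We may assume that $\frac12|\nabla u_k|^2\dd y$ and $\calH\res\Gamma_k$ converge weakly$^*$. By semicontinuity, their limits dominate the corresponding parts of $\alpha_U$. Let $\alpha$ be the sum of the two limits. Note also that $\nabla u_k\rightharpoonup\nabla U$ in $L^2_{\rm loc}$.

\textbf{Step 3: minimality.} Fix $L$ and $\lambda>\sup_{B_L}|U|$. Then $T_\lambda u_k\to U$ in $L^2(B_L)$. Along a subsequence, $\calH(\partial B_\rho\cap\{|u_k|>\lambda\})\to0$ for a.e.\ $\rho<L$. Take such a $\rho$ with $\alpha(\partial B_\rho)=0$, and a bounded $V$ with $\{V\neq U\}\Subset B_\rho$. By truncation, it is enough to consider bounded competitors. Lemma \ref{l:glue} and $\eta_k$-minimality give, for small $\delta$,
\[
\alpha(B_\rho)\leq\alpha_V(B_\rho)+C(\alpha+\alpha_V)\big(\overline B_\rho\setminus B_{\rho-\delta}\big).
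\]
Letting $\delta\to0$ we get $\alpha(B_\rho)\leq\alpha_V(B_\rho)$. Thus $U$ is a global minimizer. The choice $V=U$ shows that both parts of $\alpha$ coincide with those of $\alpha_U$. Hence $\nabla u_k\to\nabla U$ strongly in $L^2_{\rm loc}$, and $\calH\res\Gamma_k$ converges to $\calH\res J_U$.
\end{proof}

Let $\calG$ be the set of all the limits obtained in Proposition \ref{p:compact}. We identify its elements with the functions $U$, and write $A$ for the support of $\calH\res J_U$. The set $\calG$ is invariant under the dilations $U\mapsto U_\lambda:=\lambda^{-1/2}U(\lambda\,\cdot)$. By a diagonal argument it is compact. By the H\"older bound, convergence in $\calG$ implies $L^2_{\rm loc}$ convergence of the functions. We set
\[
\calG_0:=\{U\in\calG:\ 0\in A\},\qquad\calC:=\{U\in\calG_0:\ U_\lambda=U\text{ for all }\lambda>0\}.
\]
By Theorem \ref{thm:density}, these sets are compact and dilation invariant as well.

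\begin{lemma}\label{l:thin}
Every $U\in\calG$ is odd with respect to $\Pi$. Let $w\in H^1_{\rm loc}(\R^d)$ be the even function that agrees with $U$ on one side of $\Pi$. Then
\begin{enumerate}
\item[(i)] $\int\nabla w\cdot\nabla\psi=0$ for every even, compactly supported $\psi\in H^1$ whose trace vanishes on $\Pi\setminus A$;
\item[(ii)] $A$ contains no neighborhood of $0$ in $\Pi$;
\item[(iii)] $\displaystyle\int_{\R^d}|y|^{-n}\Big(\partial_rU-\frac U{2|y|}\Big)^2\dd y\leq C$, where $\partial_r$ is the radial derivative.
\end{enumerate}
\end{lemma}

\begin{proof}
The even part of $U$ has no jump, and the energies of the even and odd parts add up. By minimality the even part is harmonic. Since it is bounded by $C|y|^{1/2}$, it vanishes. Thus $J_U=\Pi\cap\{w\neq0\}$, and $w$ minimizes $\calE(w)+\calH(\Pi\cap\{w\neq0\})$ with respect to even, compactly supported perturbations. Since $\calH(A\setminus J_U)=0$, adding a multiple of $\psi$ does not increase the second term. This proves (i).

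If $A\supset\Pi\cap B_\rho$, then $w$ is harmonic in $B_\rho$ by (i), so that $|w(y)|=O(|y|)$ near $0$. Cutting $w$ off to zero in $B_s$ then costs $O(s^d)$ in energy and saves the area $\omega_ns^n$. For small $s$ this contradicts minimality, and (ii) follows.

Part (iii) is the Weiss formula of \cite{AP,DS}, whose short proof needs no sign condition. Let $F(\rho):=\int_{B_\rho}|\nabla w|^2+2\calH(J_U\cap B_\rho)$. Comparison with the $\frac12$-homogeneous extension of $w|_{\partial B_\rho}$ gives, for a.e.\ $\rho$,
\[
F(\rho)\leq\frac\rho n\Big(F'(\rho)-\int_{\partial B_\rho}\Big((\partial_rw)^2-\frac{w^2}{4\rho^2}\Big)\dd\calH\Big).
\]
Hence $W(\rho):=\rho^{-n}F(\rho)-\frac12\rho^{-n-1}\int_{\partial B_\rho}w^2$ satisfies
\[
W'(\rho)\geq\rho^{-n}\int_{\partial B_\rho}\Big(\partial_rw-\frac w{2\rho}\Big)^2\dd\calH .
\]
Since $|W|\leq C$, (iii) follows by integration.
\end{proof}

We now fix the density threshold $c_0:=\min\{c_1,2^{-n-1}c_*\}$.

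\begin{lemma}\label{l:conseq}
There are $\eta_0>0$ and a dyadic number $\delta_0>0$ such that every $\eta_0$-minimal triple $(x,i,r)$ has the following two properties.
\begin{enumerate}
\item[(i)] If $\Theta(x,i,r)\geq c_0$, then $\Theta(x,i,2r)\geq c_0$.
\item[(ii)] There are $y\in B_{r/4}(x)$ and a dyadic $\delta\in[\delta_0,1/16]$ with
\[
\calH(\Gamma(T)\cap B_{\delta r}(y))\geq\tfrac12\omega_n(\delta r)^n,\qquad\calH\big(\Gamma(t_i(x))\cap B_{3\delta r}(y)\big)<c_0(\delta r)^n .
\]
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] For every $\eps>0$ there is $\eta>0$ such that $\sfd(\Bl(t_i(x),x,r),\calG_0)<\eps$ whenever $(x,i,r)$ is $\eta$-minimal and $\Theta(x,i,2^{-l}r)\geq c_0$ for all integers $0\leq l\leq1/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we take a sequence of counterexamples, with $\eta_k\to0$ (and $\delta_0\to0$ in (ii)), and its limit $U$ from Proposition \ref{p:compact}.

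In (i), $A$ meets $\overline B_1$. Then $\calH(J_U\cap B_2)\geq c_*>2^nc_0$, which is a contradiction.

In (ii), Lemma \ref{l:thin}(ii) and the closedness of $A$ provide $y\in\Pi\cap B_{1/4}$ and a dyadic $\delta\leq1/16$ with $\overline B_{3\delta}(y)\cap A=\emptyset$. By (P1), this choice works for all large $k$.

In (iii), $A$ meets every neighborhood of $0$, so that $U\in\calG_0$.
\end{proof}

\section{Behavior near the crack front}\label{s:6}

We say that a set $\mathscr A$ of pairs $(\xi,\zeta)$ is \emph{typical} if, for every $\eps>0$,
\begin{equation}\label{typical}
\lim_{N\to\infty}\frac1N\sum_{j=0}^N\calH\big(\{x\in\Sigma:\ \sfd(\Bl(\tau(x),x,r_j),\mathscr A)>\eps\}\big)=0 .
\end{equation}
The following result is the core of the paper. It says that, at the breaking time, irreversibility is invisible at most scales.

\begin{proposition}\label{p:core}
The set $\calG_0$ is typical.
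\end{proposition}

\begin{proof}
Fix $\eps>0$. We choose, in this order:
\begin{itemize}
\item[-] $\eta=2^{-p}\leq\eta_0$, as in Lemma \ref{l:conseq}(iii) for $\eps/2$;
\item[-] an arbitrary $\eta'>0$ with $\eta'<c_0$ and $2\eta'\leq\eta^d$;
\item[-] $i_1\geq i_0$ with $2^n\sum_{i>i_1}2^{-i}\leq\eta'/3$.
\end{itemize}
All the assertions below hold for $N$ large, depending on these choices but not on $x\in\Sigma$. Let $M:=\lceil(\log N)^2\rceil$, and let $I$ be the least integer with $k_I\geq dN$. Then $I\leq C\log N$ and $k_I\leq2dN$.

In this proof $[j,j']$ denotes an interval of integers. For $x\in\Sigma$ we write $\Theta_i(j):=\Theta(x,i,r_j)$ and define the following subsets of $[0,N]$:
\begin{align*}
\mathsf B&:=\{j:\ j\leq\sqrt N\ \text{ or }\ \beta(x,r_j)>N^{-1/2}\},\\
\mathsf S_i&:=\{j:\ \Theta_i(j)\geq c_0\},\\
\mathsf F_i&:=\{j:\ [j-2M,j]\text{ meets }\mathsf B\cup\mathsf S_i\}.
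\end{align*}
The sets $\mathsf S_i$ and $\mathsf F_i$ increase with $i$. By (P2), $\#\mathsf B\leq C\sqrt N$. By (P5), $\Theta_{i_1}(j)\leq\eta'/3$ for $j>\sqrt N$, and hence $\mathsf S_{i_1}\subset\mathsf B$. Property (P4) applies at all the scales $j>\sqrt N$ for all $i\in[i_1+1,I]$, because $2^{-\sqrt N}\leq8^{-I}$.

\smallskip
\textbf{Step 1: a sparse crack does not grow.} We claim that, for $i\in[i_1,I]$ and $j\in[0,N]$,
\begin{equation}\label{cloud}
[j-M,j]\cap(\mathsf B\cup\mathsf S_i)=\emptyset\quad\Longrightarrow\quad\Theta_i(j)\leq\eta' .
\end{equation}
At each scale in $[j-M,j]$, the rescaled set $\Gamma(T)$ is $b$-flat with $b:=N^{-1/8}$. Indeed, for an almost optimal hyperplane, Chebyshev's inequality bounds the area outside the slab by $2N^{-1/2}b^{-2}\leq b$. This hyperplane meets $B_{1/4}$ by \eqref{ahlfors}.

Let $i_1<i'\leq i$. Since $\mathsf S_{i'}\subset\mathsf S_i$, Lemma \ref{l:local} applies at time $t_{i'}(x)$ at all these scales. Starting from \eqref{upper} and iterating part (ii) of that lemma, we bound the normalized energy at scale $r_{j-1}$ by
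\[
C\big(2^{-M/2}+N^{-1/16}\big)\leq CN^{-1/16}.
\]
Part (iii) in the ball $B_{r_{j-1}}(x)$, together with (P4), then gives
\[
\Theta_{i'}(j)-\Theta_{i'-1}(j)\leq2^n2^{-i'}+CN^{-1/32}.
\]
Summing over $i'$, we get $\Theta_i(j)\leq\frac23\eta'+CIN^{-1/32}\leq\eta'$, which is \eqref{cloud}.

\smallskip
\textbf{Step 2: counting the scales.} Let $i\in[i_1+1,I]$ and $j\in[0,N]\setminus\mathsf F_{i-1}$. Since $p\leq M$, \eqref{cloud} gives $\Theta_{i-1}(j-p)\leq\eta'$. By \eqref{forget} and (P4),
\[
D\big(u(t_i(x)),\emptyset,\Gamma(t_i(x));B_{r_j/\eta}(x)\big)\leq(2^{-i}+\eta')\,\eta^{-n}r_j^n\leq\eta\,r_j^n .
\]
Therefore
\begin{equation}\label{etamin}
(x,i,r_j)\text{ is }\eta\text{-minimal for all }j\in[0,N]\setminus\mathsf F_{i-1}.
\end{equation}
By Lemma \ref{l:conseq}(i), $j\in\mathsf S_i\setminus\mathsf F_{i-1}$ implies $j-1\in\mathsf S_i$.

Call a maximal interval of $[0,N]\setminus\mathsf F_{i-1}$ a \emph{gap} of $\mathsf F_{i-1}$. In every gap $G$, the set $\mathsf S_i\cap G$ is then an initial segment, possibly empty. So is $\mathsf F_i\cap G$, which has at most $2M$ further points. This has two consequences. First, $\mathsf F_i$ has no more gaps than $\mathsf F_{i-1}$. Second, all but at most $3M$ points $j\in\mathsf F_i\cap G$ satisfy $[j,j+M]\subset\mathsf S_i\cap G$.

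The set $\mathsf F_{i_1}$ has at most $C\sqrt N$ gaps and at most $CM\sqrt N$ elements. Hence, for each $x\in\Sigma$, all but $CIM\sqrt N=o(N)$ scales $j\in[0,N]$ satisfy one of the conditions
\begin{enumerate}
\item[(a)] $j\notin\mathsf F_I$;
\item[(b$_i$)] $[j,j+M]\subset\mathsf S_i\setminus\mathsf F_{i-1}$, for some $i\in[i_1+1,I]$.
\end{enumerate}
In the remaining steps we fix $j$ and put $r:=r_j$.

\smallskip
\textbf{Step 3: case (a) is rare.} If (a) holds at $x$, then \eqref{cloud} and (P3) give
\[
\calH\big(\Gamma(\tau(x))\cap B_r(x)\big)\leq\eta'r^n+2^{-dN}\leq2\eta'r^n .
\]
By \eqref{ahlfors}, $\Sigma$ is covered by at most $Cr^{-n}$ balls $B$ of radius $r/2$. If $x\in B$, then $B\subset B_r(x)$, so that $\calH(\Gamma(\tau(x))\cap B)\leq2\eta'r^n$. By (I) and \eqref{noatoms}, the points of $\Gc\cap B$ with the latter property have measure at most $2\eta'r^n$: they are the first ones to break in $B$. Hence (a) holds on a subset of $\Sigma$ of measure at most $C\eta'$.

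\smallskip
\textbf{Step 4: in case (b$_i$) the point lies in a thin set.} Fix $i$ and let $Z$ be the Borel set of the $x\in\Sigma$ satisfying (b$_i$). Fix an integer $L$ with $2^{-L}\leq\eps/4$. We claim that there is $\gamma>0$, independent of $N$, $i$, $j$, such that
\begin{equation}\label{thinset}
\calH\big(\{x\in Z:\ t_i(x)=t\}\cap B_{Lr}(y_0)\big)\leq CL^n2^{-\gamma M}r^n\qquad\text{for all }t\text{ and }y_0 .
\end{equation}
Let $Y$ be the set on the left-hand side, and put
\[
f(\rho):=\calH\big(\Gamma(T)\cap\{\dist(\cdot,Y)<\rho\}\big).
\]
Let $\rho$ be dyadic with $r_{j+M}\leq\delta_0\rho$ and $\rho\leq r$. Choose a maximal $\rho$-separated subset $\{x_1,\dots,x_\ell\}$ of $Y$. By \eqref{ahlfors}, $f(\rho)\leq C\ell\rho^n$.

By \eqref{etamin}, Lemma \ref{l:conseq}(ii) applies to each $(x_\alpha,i,\rho)$. It gives balls $B_{\delta_\alpha\rho}(y_\alpha)\subset B_{\rho/2}(x_\alpha)$, which are pairwise disjoint. No $z\in Y$ belongs to $B_{2\delta_\alpha\rho}(y_\alpha)$. Otherwise we would have $B_{\delta_\alpha\rho}(z)\subset B_{3\delta_\alpha\rho}(y_\alpha)$ and $t_i(z)=t_i(x_\alpha)$, whence $\Theta(z,i,\delta_\alpha\rho)<c_0$, contrary to (b$_i$). Thus the balls $B_{\delta_\alpha\rho}(y_\alpha)$ have distance at least $\delta_0\rho$ from $Y$, and
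\[
f(\rho)-f(\delta_0\rho)\geq\tfrac12\omega_n\ell(\delta_0\rho)^n\geq cf(\rho).
\]
We iterate this inequality $\lfloor M/\log_2(1/\delta_0)\rfloor$ times, starting from $f(r)\leq CL^nr^n$. Since $\calH(Y)\leq f(\rho)$ for every $\rho$, \eqref{thinset} follows.

\smallskip
\textbf{Step 5: from the grid time to the breaking time.} By \eqref{etamin} and Lemma \ref{l:conseq}(iii),
\begin{equation}\label{gridgood}
\sfd\big(\Bl(t_i(x),x,r),\calG_0\big)<\eps/2\qquad\text{for all }x\in Z .
\end{equation}
We link $t_i(x)$ to $\tau(x)$ through the times $t^l(x)$, $k_i\leq l\leq k_I$. Let $l>k_i$, and let $t\in\calT_l$ be a value of $t^l$ on $\Sigma$. Denote by $s$ the corresponding value of $t^{l-1}$, and set
\[
\zeta_{l,t}:=|\nabla u(t)-\nabla u(s)|^2\dd y+\calH\res(\Gamma(t)\setminus\Gamma(s)).
\]
By (P3) and Lemma \ref{l:two}(i), this measure has mass at most $C2^{-l}$. Hence $\sum_t\zeta_{l,t}(\R^d)\leq C$. Define
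\[
X_l(x):=r^{-n}\zeta_{l,t^l(x)}(B_{Lr}(x)).
\]
Since $t^l(x)$ determines $t_i(x)$, Fubini's theorem and \eqref{thinset} give
\begin{equation}\label{fubini}
\int_ZX_l\dd\calH=\sum_t\int r^{-n}\calH\big(\{x\in Z:\ t^l(x)=t\}\cap B_{Lr}(y)\big)\dd\zeta_{l,t}(y)\leq CL^n2^{-\gamma M}.
\end{equation}
The last link, from $t^{k_I}(x)$ to $\tau(x)$, is controlled by Lemma \ref{l:two}(i), because $r^{-n}2^{-k_I}\leq2^{-N}$. Recalling \eqref{metric}, we obtain
\[
\sfd\big(\Bl(\tau(x),x,r),\Bl(t_i(x),x,r)\big)\leq\frac\eps4+C2^{-N/2}+\sum_{l=k_i+1}^{k_I}\big(X_l(x)^{1/2}+X_l(x)\big).
\]
The sum has at most $2dN$ terms. By \eqref{gridgood}, \eqref{fubini}, and the inequalities of Cauchy--Schwarz and Chebyshev,
\[
\calH\big(\{x\in Z:\ \sfd(\Bl(\tau(x),x,r),\calG_0)>\eps\}\big)\leq C_\eps N2^{-\gamma M/2}.
\]
Since $M\geq(\log N)^2$, the sum of these bounds over $i\leq I$ tends to $0$, uniformly in $j$.

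Together with Steps 2 and 3, this shows that the upper limit of the averages in \eqref{typical} is at most $C\eta'$. As $\eta'$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{s:7}

It remains to replace $\calG_0$ first by $\calC$, and then by $\calK$.

\begin{proposition}\label{p:cones}
The set $\calC$ is typical.
\end{proposition}

\begin{proof}
Fix $\eps>0$. By compactness there are $L$ and $\eps'>0$ such that $U\in\calG_0$ satisfies $\sfd(U,\calC)<\eps/2$ whenever the integral in Lemma \ref{l:thin}(iii), restricted to $B_L\setminus B_{1/L}$, is less than $\eps'$. That integral is dilation invariant. Hence there is $K_\eps$ such that, for every $U\in\calG_0$, at most $K_\eps$ integers $l$ satisfy $\sfd(U_{2^{-l}},\calC)\geq\eps/2$.

Fix an integer $\ell$. Dilations are continuous and $\calG_0$ is compact. So there is $\eps''>0$ with the following property: if $\sfd(\Bl(\tau(x),x,r_j),\calG_0)\leq\eps''$, then at most $K_\eps$ of the blow-ups at the scales $r_j,\dots,r_{j+\ell-1}$ have distance larger than $\eps$ from $\calC$. Average this over $j$ and $x$, and use Proposition \ref{p:core}. The upper limit in \eqref{typical} for $\calC$ is then at most $\calH(\Sigma)K_\eps/\ell$. Letting $\ell\to\infty$ concludes the proof.
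\end{proof}

For $U\in\calC$ the set $A$ is a closed cone in $\Pi$. It has positive measure, and $A\neq\Pi$ by Lemma \ref{l:thin}(ii).

\begin{lemma}\label{l:rigid}
Let $U,U'\in\calC$, with cracks $A$ and $A'$.
\begin{enumerate}
\item[(i)] If $A'\subset A$, then $A'=A$.
\item[(ii)] If $A$ is a half-hyperplane, then $U\in\calK$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\vartriangleright$ (i): The two cracks lie in the same hyperplane $\Pi$. Let $w,w'$ be the even functions of Lemma \ref{l:thin}. Set $\lambda_*:=\frac12(n-\frac12)$ and
\[
Q(\psi,\psi'):=\int_{\partial B_1}\big(\nabla_{\rm tan}\psi\cdot\nabla_{\rm tan}\psi'-\lambda_*\psi\psi'\big)\dd\calH .
\]
By Lemma \ref{l:thin}(i) and homogeneity, $Q(w,\psi)=0$ for every even $\psi\in H^1(\partial B_1)$ vanishing on $\Pi\setminus A$. Thus $Q(w,w)=Q(w,w')=0$, and likewise $Q(w',w')=0$. So $Q$ vanishes on the span of $w$ and $w'$.

The first positive eigenvalue of the sphere is $n>\lambda_*$. Hence this span contains no nonzero function with mean zero, and it must be one-dimensional. Therefore $w'$ is a nonzero multiple of $w$, and $A'=A$.

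$\vartriangleright$ (ii): We may assume $A=A_*$. The same argument with $w'=|U_*|$ gives $U=\kappa U_*$. Deform $U$ along the flow of $\varphi e_1$, with $\varphi\in C_c^\infty(\R^d)$. The area changes at the rate $\int\varphi\dd\calH^{n-1}$, the integral being taken over the edge of $A_*$. By the classical computation of the energy release rate, the energy changes at $-\kappa^2$ times this rate (cf.\ \cite[Sec.\ 3]{DS}, where the area has half the weight). Minimality gives $\kappa^2=1$. The sign of $\kappa$ is absorbed by the reflection across $\Pi$.
\end{proof}

\begin{proposition}\label{p:flat}
The set $\calK$ is typical.
\end{proposition}

\begin{proof}
Suppose that \eqref{typical} fails for $\calK$ and some $\eps>0$.

\textbf{Step 1: choice of the points.} For integers $k\geq1$ and $j$, set
\begin{gather*}
Y_{j,k}:=\{y\in\Sigma:\ \sfd(\Bl(\tau(y),y,r_j),\calC)\leq1/k\},\\
f_{j,k}(x):=r_j^{-n}\calH\big((\Gamma(T)\setminus Y_{j,k})\cap B_{r_j}(x)\big).
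\end{gather*}
The set $\Gamma(T)\setminus\Sigma$ has density zero at a.e.\ point of $\Sigma$. Hence, by \eqref{ahlfors}, dominated convergence, and Fubini's theorem,
\[
\int_\Sigma f_{j,k}\dd\calH\leq o(1)+C\calH(\Sigma\setminus Y_{j,k})\qquad\text{as }j\to\infty .
\]
By Proposition \ref{p:cones}, for fixed $k$ the averages over $j\leq N$ of the right-hand side tend to $0$. We can therefore find $j_k\geq k$ and $x_k\in Y_k:=Y_{j_k,k}$ such that, with $\rho_k:=r_{j_k}$,
\begin{equation}\label{far}
f_{j_k,k}(x_k)\leq1/k,\qquad\sfd\big(\Bl(\tau(x_k),x_k,\rho_k),\calK\big)>\eps .
\end{equation}
Along a subsequence, $\Pi_{x_k}\to\Pi$ and these blow-ups converge to some $U\in\calC$. By (P1), its crack $A$ lies in $\Pi$.

\textbf{Step 2: the translates of $A$ are ordered.} Let $z\in\Pi\cap B_1$. By (P1) and \eqref{far}, there are $y_k\in Y_k$ with $(y_k-x_k)/\rho_k\to z$. Along a subsequence, $\Bl(\tau(y_k),y_k,\rho_k)$ converges to an element of $\calC$ with crack $A_z$. By (I), one of the sets $\Gamma(\tau(y_k))$ and $\Gamma(\tau(x_k))$ contains the other, and we may assume that the order does not depend on $k$. Passing to the limit in the corresponding measures, we find
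\[
z+A_z\subset A\qquad\text{or}\qquad A\subset z+A_z .
\]
Since $A$ and $A_z$ are closed cones, dilating these inclusions by a factor tending to $0$ gives $A_z\subset A$ or $A\subset A_z$. By Lemma \ref{l:rigid}(i), $A_z=A$. Hence $z+A\subset A$ or $-z+A\subset A$.

\textbf{Step 3: conclusion.} The set $H:=\{z\in\Pi:\ z+A\subset A\}$ is a closed convex cone. By Step 2, $H\cup(-H)=\Pi$. Moreover $H\subset A\neq\Pi$, because $0\in A$. Thus $H$ is a closed half-space of $\Pi$. The cone $A=A+H$ is a union of translates of $H$ and differs from $\Pi$, so that $A=H$. By Lemma \ref{l:rigid}(ii), $U\in\calK$. This contradicts \eqref{far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\calK$ is compact, and each of its elements is fixed by the dilations. Hence, for every $\eps>0$ there is $\eps'>0$ such that $\sfd(\Bl(t,x,r_j),\calK)\leq\eps'$ implies $\sfd(\Bl(t,x,\rho),\calK)\leq\eps$ for all $\rho\in[r_{j+1},r_j]$. Since $\sfd\leq1$, Proposition \ref{p:flat} gives \eqref{main} with $\Sigma$ in place of $\Gc$. The contribution of $\Gc\setminus\Sigma$ is at most its measure, which is arbitrarily small by Lemma \ref{l:typical}.
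\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write $\phi_x(\rho):=\sfd(\Bl(\tau(x),x,\rho),\calK)$. By \eqref{main} there is a sequence $s_k\downarrow0$, with $\log s_{k-1}/\log s_k\to0$, such that
\[
a_k(x):=\frac1{|\log s_k|}\int_{s_k}^1\phi_x(\rho)\frac{\dd\rho}\rho\to0\qquad\text{for }\calH\text{-a.e.\ }x\in\Gc .
\]
Let $\mathcal R_x$ be the union over $k$ of the sets $\{\rho\in(s_k,s_{k-1}]:\ \phi_x(\rho)\leq\sqrt{a_k(x)}\}$. By Chebyshev's inequality, its logarithmic density in $(s_k,1)$ tends to $1$. By construction, $\phi_x\to0$ along $\mathcal R_x$. Finally, \eqref{rates} follows from $\int_{B_1}|\nabla U_*|^2=\omega_n$ and $\calH(A_*\cap B_1)=\omega_n/2$, since $\calH(A_*\cap\partial B_1)=0$.
\end{proof}

\end{document}
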